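\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{propn}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\esc}{\mathrm{esc}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\iic}{\mathrm{IIC}}

\begin{document}

\title{Anomalous diffusion and heat kernel estimates\\for critical percolation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that random walk on the clusters of critical bond percolation on $\Z^d$ is subdiffusive, by a power, for every $d\geq2$. This was previously known for $d=2$ and for $d\geq 11$. We show that, outside an event of stretched exponentially small probability, the walk needs more than $r^{2+\varepsilon}$ steps to travel a distance $r$. It follows that the heat kernel on the incipient infinite cluster satisfies a quenched sub-Gaussian upper bound, and that the diffusivity of the supercritical infinite cluster is bounded by a positive power of $p-p_c$. In dimensions $d\geq3$, the proof uses no upper bound on critical connection probabilities.
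\end{abstract}

\section{Introduction}

Random walk on a critical percolation cluster, the `ant in the labyrinth' of de Gennes \cite{deGennes}, is the basic model of anomalous diffusion in a disordered medium. On a supercritical cluster the walk is diffusive and has Gaussian heat kernel bounds \cite{Barlow}. At criticality it is expected to need about $r^{d_w}$ steps to travel a distance $r$, where $d_w>2$ in every dimension. This problem motivated Croydon's volume and heat kernel estimates for the continuum random tree \cite{Croydon}, and in high dimensions the tree picture has now been confirmed: the exponents were found in \cite{KozmaNachmias}, \cite{HHH}, and the scaling limit in \cite{BRH}, \cite{CCF}. For the nearest-neighbour lattice, the mean-field input to these works is available only when $d\geq11$, see \cite{FvdH}. In the plane, subdiffusivity is a theorem of Kesten \cite{KestenRW}, which was refined in \cite{DHS}, \cite{GL}; for the scaling limit on the triangular lattice, see \cite{DMMY}. In the remaining dimensions, which include $d=3$, the inequality $d_w>2$ has been a conjecture (see \cite{GHL}, Section 1.1). In this article we prove it for every $d\geq2$.

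Let $\PP_p$ be the law of nearest-neighbour bond percolation on $\Z^d$, and $p_c$ the critical probability. Given a configuration $\omega$, we write $X=(X_n)_{n\geq0}$ for the discrete time simple random walk on the open edges (it stays put at an isolated vertex), and $Y=(Y_t)_{t\geq0}$ for the continuous time walk that crosses each open edge at rate one. Their laws, when they start at $x$, are both denoted by $P^\omega_x$. The supremum norm is written $|\cdot|$, and we set
\[\Lambda_r:=\{x\in\Z^d:|x|\leq r\},\quad \tau_r:=\inf\{n:|X_n-X_0|\geq r\},\quad T_r:=\inf\{t:|Y_t-Y_0|\geq r\}.\]
Throughout, $d\geq2$ and deterministic constants depend only on $d$.

On the continuum random tree, the time scale of the diffusion is found by estimating volume and resistance separately. We estimate their product directly. Call the distance $|x-y|$ between the ends $x,y$ of a path its \emph{span}. For a finite connected subgraph $Q$ of $\Z^d$, with $|Q|$ vertices, and an integer $s\geq1$, define the \emph{modulus}
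\[M_s(Q):=\min\Big\{\sum_{y\in Q}\rho(y)^2:\ \rho\geq0,\ \sum_{y\in\gamma}\rho(y)\geq s\mbox{ for all paths $\gamma$ in $Q$ of span at least $s$}\Big\}.\]
The choice $\rho\equiv1$ gives $M_s(Q)\leq|Q|$. Our first result is that near $p_c$ this bound can be improved by a power.

\begin{thm}\label{modthm}
There exist $\zeta>0$ and $s_0$ such that the following holds for all integers $s\geq s_0$ and all $p\leq p_c+s^{-1}$. If $G$ is a finite subgraph of $\Z^d$ and $Q$ is the open cluster in $G$ of a fixed vertex, then
\[\PP_p\left(M_s(Q)>s^{-\zeta}|Q|\right)\leq e^{-\sqrt s}.\]
\end{thm}

Using the $\rho$-distance as a test function, one sees that the effective resistance in $Q$ between two sets that are a distance $s$ apart is at least $s^2/(4dM_s(Q))$. The theorem therefore bounds volume times resistance below by a multiple of $s^{2+\zeta}$. Since the exceptional event is so unlikely, we can apply it to every part of a cluster at once, and this leads to our main result.

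\begin{thm}\label{exitthm}
There exist $\varepsilon\in(0,1)$ and $r_0$ such that, for all integers $r\geq r_0$ and all $p\leq p_c+r^{-1}$,
\[\PP_p\left(P^\omega_0\left(\tau_r\leq r^{2+\varepsilon}\right)>e^{-r^\varepsilon}\right)\leq e^{-r^\varepsilon}.\]
The same is true with $T_r$ in place of $\tau_r$.
\end{thm}

From now on we write $\beta:=2+\varepsilon$. By an \emph{incipient infinite cluster (IIC) measure} $\PP_{\iic}$ we mean any weak limit of measures $\PP_{p_k}(\,\cdot\,|\,0\lr A_k)$, where $p_k\to p_c$ and either the $A_k$ are non-empty subsets of $\Z^d$ whose distance from $0$ diverges, or $A_k=\infty$ and $p_k>p_c$. This includes both of Kesten's constructions \cite{KestenIIC}, and the conditioning on a distant vertex used in \cite{vdHJ}. Subsequential limits exist by compactness, and under each of them the cluster of the origin is infinite. We will not need to know that the limit is unique.

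\begin{thm}\label{quenchedthm}
There exists $c_1>0$ such that, for any IIC measure and $\PP_{\iic}$-a.e.\ $\omega$, the following statements hold.\\
(a) $P_0^\omega$-a.s., $\max_{k\leq n}|X_k|\leq n^{1/\beta}$ for all large $n$.\\
(b) There exists $n_0(\omega)$ such that, for all $n\geq n_0$, $x\in\Lambda_n$ and $y\in\Z^d$,
\[P^\omega_x(X_n=y)\leq2\exp\left\{-c_1\min\left(\left(\frac{|x-y|^\beta}{n}\right)^{1/(\beta-1)},\ \frac{|x-y|}{(\ln n)^{2/\varepsilon}}\right)\right\},\]
and also $P^\omega_x(X_{2n}=x)\geq c_1n^{-d/\beta}$.
\end{thm}

Our last estimates are annealed ones. For $p>p_c$, the walk $Y$ on the infinite cluster converges under diffusive scaling to $\sigma(p)$ times a standard Brownian motion, where $\sigma(p)>0$ is deterministic, see \cite{SS}, \cite{BB}, \cite{MP}. It is conjectured that $\sigma^2(p)$ behaves like a power of $p-p_c$, and Gu, Hutchcroft and Li \cite{GHL} recently proved that it is of order $(p-p_c)^2$ in high dimensions. We obtain a power-law upper bound in every dimension.

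\begin{thm}\label{annealedthm}
There exists $C_1<\infty$ such that, for any IIC measure,
\[\EE_{\iic}E^\omega_0\Big(\max_{k\leq n}|X_k|^2\Big)\leq C_1n^{2/\beta},\hspace{20pt}\forall n\geq1,\]
and moreover
\[\sigma^2(p)\leq C_1(p-p_c)^\varepsilon,\hspace{20pt}\forall p>p_c.\]
\end{thm}

The effective conductivity of the percolation resistor network is $\theta(p)\sigma^2(p)/2$, where $\theta(p):=\PP_p(0\lr\infty)$ (see \cite{GHL}, Section 1.3), and so it also vanishes at least as fast as a power. For $d\geq3$ our proof allows $\varepsilon=10^{-9}d^{-6}$, which is of course far from the truth. All of our results concern Euclidean distance; we do not prove subdiffusivity in the intrinsic metric of the cluster.

The closest earlier works are those of Kesten \cite{KestenRW} and Ganguly and Lee \cite{GL}. In both, a polynomial upper bound on the one-arm probability shows that the backbone is a small part of the cluster. The use of vertex weights to turn such information into a bound on the walk is taken from \cite{GL}, where the one-arm bound is identified as the missing ingredient outside the plane. The equality $\theta(p_c)=0$ has recently been established in all dimensions, following a reduction of Kozma and Nitzan \cite{KozmaNitzan}; see \cite{BR}, \cite{Gouere}, \cite{OpenAI}. Together with backbone bounds of the kind used by Chayes and Chayes \cite{CC}, it implies that $\sigma^2(p)\to0$, but gives no power. To our knowledge, no polynomial one-arm bound has been published for $3\leq d\leq10$ (see also \cite{Ising}, Section 10.1). Our argument neither uses nor proves one, and it does not rely on $\theta(p_c)=0$.

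For $d\geq3$, the proof has three steps. First, criticality forces the existence of a \emph{barrier}. This is a deterministic connected set $K$ of diameter of order $D$ such that, at the parameter $p_c-D^{b-1}$, the expected number of vertices from which an open path escapes from $K$ is at most $D^{1-b/2}$. Here $b>0$ is a small constant. This step combines a differential inequality of Duminil-Copin and Tassion \cite{DCT}, the sprinkling scheme of Benjamini and Tassion \cite{BT}, and a gluing argument of Cerf \cite{Cerf}. Second, a deterministic inequality shows that every long path must make many last exits from translates and rotations of $K$. It is here that three dimensions are needed, and the counting was suggested by Petridis's proof of the Pl\"unnecke inequality \cite{Petridis}. Weighting vertices by last exits then shows that the modulus is small at $p_c-D^{b-1}$. Third, we return to $p_c$. A path of length about $D$ uses about $D^b$ of the extra edges, but most edges of a cluster's long paths can be bypassed locally, and this more than makes up for the loss.

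The rest of the article is arranged in the following way. Section \ref{prelim} fixes notation, and Section \ref{clusters} contains some general properties of percolation clusters. Barriers are constructed in Section \ref{barriers}, and the last exit inequality is proved in Section \ref{lastexits}. In Section \ref{modulus} these are combined to prove Theorem \ref{modthm}. Theorems \ref{exitthm} and \ref{quenchedthm} are proved in Section \ref{quenched}, and Theorem \ref{annealedthm} in Section \ref{annealed}.

\section{Preliminaries}\label{prelim}

\subsection{Percolation}

Under a probability measure $\PP$, let $(U_e)$ be independent uniform $[0,1]$ labels on the edges of $\Z^d$, and call $e$ \emph{$p$-open} if $U_e\leq p$. For a subgraph $G$ of $\Z^d$ and a vertex $o$ of $G$, we write $\mathcal{C}^p_G(o)$ for the $p$-open cluster of $o$ in $G$, viewed as a graph. We omit $G$ when it is $\Z^d$. A connection \emph{off} a set $A$ is one that uses no vertex of $A$.

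The Harris and BK inequalities and Russo's formula can be found in \cite{Grimmett}. The BK inequality also applies to a $p$-open path and a $q$-open path that have no common edge, where $q\leq p<1$. To see this, replace each edge by two parallel edges that are open independently with probabilities $q$ and $(p-q)/(1-q)$. We will use the standard bounds (see \cite{DCT})
\begin{equation}\label{standard}
\PP_{p_c}(0\lr\partial\Lambda_n)\geq cn^{1-d},\hspace{30pt}\theta(p)\geq c(p-p_c),
\end{equation}
where $\partial\Lambda_n:=\{x:|x|=n\}$. We also need the following consequence of \cite{LSS}: for each $k$, a $k$-dependent site percolation on $\Z^d$ has an infinite cluster if every site is open with probability close enough to one.

\subsection{Pieces and weights}

Paths are nearest-neighbour and self-avoiding. The \emph{$\rho$-weight} of a path is the sum of $\rho$ over its vertices. Given a partition of $\Z^d$ into cubes, the \emph{pieces} of a subgraph $Q$ are the connected components that remain when all edges of $Q$ between different cubes are deleted.

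For an integer $L\geq1$, consider the $2^d$ partitions into cubes $z+4Lk+\{0,\dots,4L-1\}^d$, $k\in\Z^d$, that are indexed by $z\in\{0,2L\}^d$. The pieces of $Q$ for all of these partitions, listed with multiplicity, will be called its \emph{$L$-pieces}.

\begin{lem}\label{patch}
Let $Q$ be a finite connected subgraph of $\Z^d$. For each $L$-piece $Q'$, let $\rho_{Q'}$ attain the minimum in $M_L(Q')$, extend it by zero, and put $\rho:=\max_{Q'}\rho_{Q'}$. If $s>L$, then every path in $Q$ of span at least $s$ has $\rho$-weight at least $s/4$. In particular, $M_s(Q)\leq16\sum_{Q'}M_L(Q')$.
\end{lem}
\begin{proof}
Follow the path until it is first at distance $L$ from its starting point, take one more step, and repeat. This produces at least $\lfloor s/(L+1)\rfloor\geq s/(4L)$ vertex-disjoint subpaths of span $L$, each of which is contained in a translate of $\Lambda_L$. Every such translate lies in a cube of one of the partitions. Hence each subpath lies in an $L$-piece, and has $\rho$-weight at least $L$. For the last claim, use the weight $4\rho$.
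\end{proof}

\subsection{Other notation}

We write $\Lambda_r(x):=x+\Lambda_r$, and identify a set of vertices with the subgraph that it induces. The group of signed permutations of the coordinates is denoted by $\Gamma$. Constants $c,C\in(0,\infty)$ may change from line to line, and `large' means larger than a constant that depends only on $d$. We fix
\[b:=\frac1{100d},\hspace{30pt}a:=\frac{b}{30d^2}.\]

\section{Percolation cluster properties}\label{clusters}

We begin with a polynomial lower bound on connection probabilities, proved by a well-known reflection argument (cf.\ \cite{Cerf}), and a consequence of it for IIC measures.

\begin{lem}\label{connect}
Suppose that $s$ is a large integer, $q\geq p_c/2$ and $\PP_q(0\lr\partial\Lambda_{2s})\geq s^{-2d}$. Then
\[\PP_q(0\lr x\mbox{ in }\Lambda_{10s})\geq s^{-9d^2},\hspace{20pt}\forall x\in\Lambda_{3s}.\]
\end{lem}
\begin{proof}
For $1\leq k\leq2s$, some $y\in\partial\Lambda_k$ satisfies $\PP_q(0\lr y\mbox{ in }\Lambda_k)\geq s^{-2d}/|\Lambda_{2s}|\geq s^{-4d}$. By symmetry we may suppose that $y_1=k$. Reflecting in the hyperplane $\{x_1=k\}$ and applying the Harris inequality, we obtain $\PP_q(0\lr2ke_1\mbox{ in }\Lambda_{3k})\geq s^{-8d}$. The same holds in each coordinate direction. Any $x\in\Lambda_{3s}$ can be reached from $0$, through points of $\Lambda_{3s}$, by at most $d$ moves of this kind and $d$ single edges. The Harris inequality now gives the lower bound $(p_c/2)^ds^{-8d^2}$.
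\end{proof}

\begin{lem}\label{abscont}
If $r$ is a large integer and the event $F$ depends only on the edges of $\Lambda_r$, then $\PP_{\iic}(F)\leq r^{10d^2}\PP_{p_c}(F)$ for any IIC measure.
\end{lem}
\begin{proof}
The event $\{\Lambda_r\lr A_k\}$ does not depend on the edges of $\Lambda_r$. Hence, by the Harris inequality,
\[\PP_{p_k}(F\,|\,0\lr A_k)\leq\PP_{p_k}(F)\sum_{x\in\Lambda_r}\frac{\PP_{p_k}(x\lr A_k)}{\PP_{p_k}(0\lr A_k)}\leq\sum_{x\in\Lambda_r}\frac{\PP_{p_k}(F)}{\PP_{p_k}(0\lr x\mbox{ in }\Lambda_{10r})}.\]
Let $k\to\infty$, and apply Lemma \ref{connect} at $p_c$, as we may by (\ref{standard}).
\end{proof}

The next lemma explains why we work in an arbitrary subgraph: a first moment bound that holds in all subgraphs can be summed over the pieces of a cluster, and is then concentrated.

\begin{lem}\label{explore}
Fix $p$ and $\eta\in[0,1]$. Let $f$ be a function on the finite connected subgraphs of $\Z^d$ such that $0\leq f(Q)\leq|Q|$ and $\EE f(\mathcal{C}^p_G(o))\leq\eta\EE|\mathcal{C}^p_G(o)|$ for every finite $G$ and every $o\in G$. Fix such a pair $G,o$ and a partition into cubes of $n^d$ vertices, and let $Q_1,Q_2,\dots$ be the pieces of $Q=\mathcal{C}^p_G(o)$. Then, for $t\geq0$,
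\[\EE\sum_if(Q_i)\leq\eta\EE|Q|,\hspace{30pt}\PP\Big(\sum_if(Q_i)\geq2\eta|Q|+5n^dt\Big)\leq e^{-t}.\]
\end{lem}
\begin{proof}
We find the pieces one at a time, starting with the piece of $o$. Suppose that $Q_1,\dots,Q_{i-1}$ have been found, and that we have examined exactly those edges of $G$ that meet them. Denote this information by $\mathcal{F}_{i-1}$. If $Q$ has not been exhausted, choose by a fixed rule a new vertex $o'$ that is joined to one of these pieces by an open edge. Let $G'$ be the subgraph of $G$ induced by the vertices in the cube of $o'$ that have not yet been found. The piece of $o'$ is $Q_i=\mathcal{C}^p_{G'}(o')$, and no edge of $G'$ has been examined. Thus
\[\EE(f(Q_i)\,|\,\mathcal{F}_{i-1})\leq\eta\,\EE(|Q_i|\,|\,\mathcal{F}_{i-1}),\]
where we set $f(Q_i)=|Q_i|=0$ once $Q$ has been exhausted. Summing over $i\leq|G|$ proves the first claim. Now put $z_i:=(f(Q_i)-2\eta|Q_i|)/(5n^d)$. Then $|z_i|\leq1$ and $z_i^2\leq(f(Q_i)+4\eta|Q_i|)/(25n^d)$, so that
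\[\EE(e^{z_i}\,|\,\mathcal{F}_{i-1})\leq1+\EE(z_i+z_i^2\,|\,\mathcal{F}_{i-1})\leq1.\]
Hence $\EE\exp(\sum_iz_i)\leq1$, and the second claim follows from Markov's inequality.
\end{proof}

A \emph{bridge} of a connected graph $Q$ is an edge whose removal disconnects it. Let $\br_m(Q)$ be the number of bridges that have at least $m$ vertices on each side. The following estimate is in the spirit of the bounds on skinny clusters in \cite{HH}.

\begin{lem}\label{bridges}
For $p\leq(1+p_c)/2$, every integer $m\geq1$, every finite $G$ and every $o\in G$,
\[\EE\,\br_m(\mathcal{C}^p_G(o))\leq Cm^{-1/4}\EE|\mathcal{C}^p_G(o)|.\]
\end{lem}
\begin{proof}
We first recall an argument of O'Donnell and Servedio \cite{OS}. In any subgraph of $\Z^d$, the event $A$ that the cluster of a given vertex has at least $m$ vertices can be decided by examining at most $2dm$ edges in succession. Let $H$ be the sum of $\one_{\{e\text{ open}\}}-p$ over the examined edges, so that $\EE H^2\leq2dmp(1-p)$. The expected number of open pivotal edges for $A$ is
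\begin{equation}\label{influence}
p\frac{d}{dp}\PP_p(A)=\frac{\EE(H\one_A)}{1-p}\leq C\sqrt m.
\end{equation}

Write $Q=\mathcal{C}^p_G(o)$. For a bridge $e$ of $Q$, let $W_e$ be the component of $Q-e$ that does not contain $o$, and let $y_e$ be the end of $e$ in $W_e$. Call $e$ \emph{heavy} if $|W_e|\geq m$. For a heavy bridge, let $\pi_e$ be the number of edges of $W_e$ whose removal from $W_e$ leaves $y_e$ in a component of fewer than $m$ vertices; for other bridges put $\pi_e=0$. Conditionally on the cluster of $o$ in $G-e$ and on $e$ being a bridge of $Q$, the graph $W_e$ is the cluster of $y_e$ in an unconditioned percolation on the rest of $G$. Since $Q$ has fewer than $|Q|$ bridges, (\ref{influence}) gives
\begin{equation}\label{pisum}
\EE\sum_e\pi_e\leq C\sqrt m\,\EE|Q|.
\end{equation}

Any two of the sets $W_e$ are nested or disjoint. For heavy bridges, put $j(e):=\lfloor|W_e|/m\rfloor\geq1$, and say that $e\sim e'$ if $j(e)=j(e')$ and $W_e$ meets $W_{e'}$. This is an equivalence relation, because a set of fewer than $(j+1)m$ vertices cannot contain two disjoint sets of at least $jm$ vertices. Choose one set $W_e$ from each class. The value of $j$ increases strictly under inclusion of the chosen sets, and the values of disjoint chosen subsets of $W_e$ sum to at most $j(e)$. By induction, a chosen set with value $j$ contains at most $2j-1$ chosen sets, itself included. There are therefore at most $2|Q|/m$ classes.

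If $e\sim e'$ and $W_{e'}\subsetneq W_e$, then $|W_e|-|W_{e'}|<m$, and so $e'$ is counted by $\pi_e$. Thus, if the classes have sizes $n_1,n_2,\dots$, we have $\sum_in_i(n_i-1)\leq2\sum_e\pi_e$, and consequently
\[\br_m(Q)\leq\sum_in_i\leq\Big(\frac{2|Q|}{m}\Big)^{1/2}\Big(|Q|+2\sum_e\pi_e\Big)^{1/2}.\]
The lemma follows from the Cauchy--Schwarz inequality and (\ref{pisum}).
\end{proof}

\section{Barriers}\label{barriers}

In this section and the next we assume that $d\geq3$. Our first result says that, slightly below $p_c$, a small box cannot be connected to a distant sphere with overwhelming probability. It is the only point at which the definition of $p_c$ enters the proof of Theorem \ref{modthm} in these dimensions.

\begin{propn}\label{finitesize}
Let $R$ be a large integer, $s:=\lfloor R^a\rfloor$ and $q:=p_c-R^{b-1}/3$. Then
\[\PP_q(\Lambda_s\not\lr\partial\Lambda_R)\geq R^{-3d}.\]
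\end{propn}
\begin{proof}
Suppose not. We will show that there is an infinite $(q+\delta)$-open cluster for $\delta:=R^{b-1}/4$, which is impossible because $q+\delta<p_c$. Our assumption implies that $\PP_q(0\lr\partial\Lambda_{2s})\geq1/(2|\Lambda_s|)$, and so Lemma \ref{connect} applies. Put $M:=\lfloor R/2\rfloor$, and let $\mathcal{G}$ be the event that, for every $y\in\Lambda_{M-s}$, there is a $q$-open path in $\Lambda_M$ from $\Lambda_s(y)$ to $\partial\Lambda_M$. Then $\PP(\mathcal{G}^c)\leq CR^{-2d}$.

For $n<M$, call an edge of $\Lambda_M$ \emph{$n$-outer} if it has an end outside $\Lambda_n$. Let $S_n$ be the set of vertices of $\partial\Lambda_n$ that are joined to $\partial\Lambda_M$ by a $q$-open path of $n$-outer edges. Every $q$-open path in $\Lambda_M$ from $\Lambda_n$ to $\partial\Lambda_M$ meets $S_n$, at its last visit to $\Lambda_n$. Consider the configuration on $\Lambda_M$ that uses the parameter $q+\delta$ for $n$-outer edges and $q$ for the others, and let $N_n$ be the number of its clusters that meet $S_n$. Put $k:=200d^2+3$ and $\ell:=\lfloor M/(2k)\rfloor$. We claim that, if $n<M$ and $n':=n-\ell\geq M/2$, then
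\begin{equation}\label{contract}
\EE\left(N_{n'}\one_{\{N_{n'}\geq2\}\cap\mathcal{G}}\right)\leq R^{-b/2}\,\EE N_n.
\end{equation}

To prove this, call an edge a \emph{middle} edge if it is $n'$-outer but not $n$-outer. For $t\in[q,q+\delta]$, let $\omega_t$ be the configuration on $\Lambda_M$ that uses the parameter $q+\delta$ for $n$-outer edges, $t$ for middle edges, and $q$ for the edges of $\Lambda_{n'}$. Call a cluster of $\omega_t$ \emph{rooted} if it meets $S_n$. Let $Z_t$ be the number of rooted clusters, and $\Pi_t$ the set of middle edges whose ends lie in different rooted clusters. Since $S_n$ does not depend on the middle edges, Russo's formula gives $-\frac{d}{dt}\EE Z_t=\EE|\Pi_t|/(1-t)$. As $Z_q=N_n$, we can fix a deterministic $t\in[q,q+\delta]$ for which
\begin{equation}\label{fewpiv}
\EE|\Pi_t|\leq\delta^{-1}\EE N_n.
\end{equation}
Let $\mathcal{P}$ be the set of pairs $(x,x')$ that lie in different rooted clusters of $\omega_t$ and satisfy
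\begin{equation}\label{pairs}
n'+10s<|x|\leq n-10s,\hspace{20pt}|x-x'|\leq3s.
\end{equation}

We first bound $\EE|\mathcal{P}|$ above. Fix $x,x'$ as in (\ref{pairs}), so that all edges of $B:=\Lambda_{10s}(x)$ are middle edges, and condition on the labels of the $n$-outer edges. Let $A$ be a set of vertices that contains $x$, meets $S_n$ and does not contain $x'$. Let $H_A$ be the event that $x'$ is connected to $S_n$ off $A$ in $\omega_t$, and $H'_A$ the event that $x'$ is connected in $B\setminus A$ to a neighbour of $A\cap B$. These events are increasing, and are jointly independent of the event that the cluster of $x$ has vertex set $A$. On the latter event, $(x,x')\in\mathcal{P}$ precisely when $H_A$ occurs, and if $H_A'$ occurs as well then $\Pi_t$ contains an edge of $B$. An open path from $x'$ to $x$ in $B$ implies $H'_A$, and so $H'_A$ has probability at least $s^{-9d^2}$ by Lemma \ref{connect}. Applying the Harris inequality to $H_A$ and $H_A'$, and summing over $A$, we find that
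\[s^{-9d^2}\,\PP((x,x')\in\mathcal{P})\leq\PP(\Pi_t\mbox{ contains an edge of }B).\]
Summing over $x$ and $x'$ gives
\begin{equation}\label{pairsupper}
\EE|\mathcal{P}|\leq Cs^{9d^2+2d}\,\EE|\Pi_t|.
\end{equation}

Next we bound $|\mathcal{P}|$ below on the event $\{N_{n'}\geq2\}\cap\mathcal{G}$. Each vertex of $S_{n'}$ lies in a rooted cluster, and $\omega_t$ is contained in the configuration that defines $N_{n'}$. Hence at least $N_{n'}$ rooted clusters meet $\Lambda_{n'}$. Let $\mathcal{C}$ be one of them, and let $n'+11s<m\leq n-11s$. Both $\mathcal{C}$ and some other rooted cluster meet $\partial\Lambda_m$. The sets
\[\{y\in\partial\Lambda_m:\Lambda_s(y)\mbox{ meets }\mathcal{C}\},\hspace{15pt}\{y\in\partial\Lambda_m:\Lambda_s(y)\mbox{ meets another rooted cluster}\}\]
are therefore non-empty, and on $\mathcal{G}$ they cover the connected set $\partial\Lambda_m$. Thus they intersect or contain adjacent points, which yields a pair $(x,x')\in\mathcal{P}$ with $x\in\mathcal{C}$ and $m-s\leq|x|\leq m+s$. Letting $m$ run over multiples of $3s$ and varying $\mathcal{C}$, we obtain $|\mathcal{P}|\geq N_{n'}\ell/(4s)$. By (\ref{fewpiv}) and (\ref{pairsupper}), the left-hand side of (\ref{contract}) is at most
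\[Cs^{10d^2}(\ell\delta)^{-1}\EE N_n\leq CR^{-2b/3}\EE N_n,\]
and the claim follows.

Put $n_i:=M-i\ell$ for $1\leq i\leq k$. Since $N_n\leq CR^d$, the claim implies that $\EE N_{n_{i+1}}\leq2+R^{-b/2}\EE N_{n_i}$. As $(k-2)b/2>d$, we deduce that $\EE N_{n_{k-1}}\leq4$. One more application of (\ref{contract}) shows that $\PP(N_{n_k}\geq2)\leq4R^{-b/2}+CR^{-2d}$. Because $n_k\geq M/2$, the following event consequently has probability as close to one as we please when $R$ is large:
\begin{quote}
there is a $q$-open path from $\Lambda_s$ to $\partial\Lambda_R$, and all $q$-open paths in $\Lambda_M$ from $\Lambda_{M/2}$ to $\partial\Lambda_M$ lie in a single $(q+\delta)$-open cluster of $\Lambda_M$.
\end{quote}
Call $z\in\Z^d$ good if the translate of this event by $\lfloor M/4\rfloor z$ occurs. The good sites form a $20$-dependent percolation, and so have an infinite cluster. If $z,z'$ are adjacent good sites, then the long path belonging to $z'$ crosses the translate of $\Lambda_M\setminus\Lambda_{M/2}$ belonging to $z$. It is therefore $(q+\delta)$-connected to the long path of $z$. This produces an infinite $(q+\delta)$-open cluster, as required.
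\end{proof}

For an integer $D\geq1$, let $\mathcal{K}_D$ be the family of connected sets $K$ such that $0\in K\subseteq\Lambda_{3D}$ and $K\not\subseteq\Lambda_D$. An \emph{escape path} from $x\in K$ is a path that starts at $x$, has no other vertex in $K$, and ends outside $\Lambda_{3D}$. Put $q(D):=p_c-D^{b-1}$, and define
\[\esc_D(K):=\sum_{x\in K}\PP\left(\mbox{there is a $q(D)$-open escape path from }x\right).\]

\begin{propn}\label{barrier}
For all large $r$, there exist an integer $D\in[r^{a/3},r]$ and a set $K\in\mathcal{K}_D$ such that $\esc_D(K)\leq D^{1-b/2}$.
\end{propn}
\begin{proof}
Let $R$ be the largest power of $3$ not exceeding $r$, let $s:=\lfloor R^a\rfloor$, and let $D_0$ be the largest power of $3$ not exceeding $\sqrt s$. Then $D_0\geq r^{a/3}$. Suppose that $\esc_D(K)>D^{1-b/2}$ for every power of three $D\in[D_0,R]$ and every $K\in\mathcal{K}_D$. Define
\[E_D(x):=\left\{\mathcal{C}^{q(D)}(x)\not\subseteq\Lambda_D(x)\right\}.\]

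Fix such a $D$. For $t\in[q(D),q(3D)]$, let $g(t)$ be the probability that $E_D(0)$ occurs and $\mathcal{C}^t(0)\subseteq\Lambda_{3D}$. This is a polynomial in $t$. On the event in question, the vertex set of $\mathcal{C}^t(0)$ is some $K\in\mathcal{K}_D$. Conditionally on $E_D(0)$ and on this set, the labels of the edges from $K$ to its complement are independent and uniform on $(t,1]$. The edges that do not meet $K$ are independent of these, and are unconditioned. The conditional probability that $\mathcal{C}^{t+h}(0)\not\subseteq\Lambda_{3D}$ is therefore at least
\[\frac{h}{1-t}\sum_{x\in K}\ \sum_{y\notin K,\,y\sim x}\PP_{q(D)}\left(y\lr\Z^d\setminus\Lambda_{3D}\mbox{ off }K\right)-O(h^2)\geq h\,\esc_D(K)-O(h^2)\]
as $h\downarrow0$. Hence $g'\leq-D^{1-b/2}g$. Since $q(3D)-q(D)\geq D^{b-1}/3$, it follows that
\begin{equation}\label{extend}
\PP\left(E_D(0)\setminus E_{3D}(0)\right)=g(q(3D))\leq\exp(-D^{b/2}/3).
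\end{equation}

Now apply our supposition to the segment $K=\{0,e_1,\dots,(D_0+1)e_1\}\in\mathcal{K}_{D_0}$. An open escape path from $x$ implies $E_{D_0}(x)$, and so $\PP(E_{D_0}(0))\geq1/(D_0+2)$. As $s\geq D_0^2$, there are $cD_0^d$ points $x\in\Lambda_s$ for which the boxes $\Lambda_{D_0+1}(x)$ are disjoint. Thus $E_{D_0}(x)$ occurs for some $x\in\Lambda_s$, except with probability $\exp(-cD_0^{d-1})$. Taking a union bound in (\ref{extend}) over $x\in\Lambda_s$ and over the scales, we conclude that $E_{3R}(x)$ occurs for some $x\in\Lambda_s$, except with a probability that decays faster than any power of $R$. On this event, $\Lambda_s$ is joined to $\partial\Lambda_R$ by a $q(3R)$-open path. Since $q(3R)\leq p_c-R^{b-1}/3$, this contradicts Proposition \ref{finitesize}.
\end{proof}

\section{Last exits from a barrier}\label{lastexits}

The results of this section are deterministic. When paths appear in sums and differences, they stand for their vertex sets, and the operations are in the sense of Minkowski.

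\begin{lem}\label{sumset}
Let $\xi$ and $\gamma$ be paths in $\Z^d$ with spans at least $D$ and $L$, respectively. There exist $g,h\in\Gamma$ and a projection $\pi$ onto three of the coordinates such that
\[|\pi(\xi-g\gamma-h\gamma)|\geq cDL^2.\]
\end{lem}
\begin{proof}
The $\Gamma$-orbit of any non-zero vector spans $\R^d$. Hence $\max_{g,h,\pi}|\det(\pi v,\pi gw,\pi hw)|$ is strictly positive for unit vectors $v,w$, and by compactness it is bounded below. Applying this to the displacements $v,w$ of $\xi,\gamma$, we can choose $g,h,\pi$ so that the vectors $v_1:=\pi v$, $v_2:=-\pi gw$, $v_3:=-\pi hw$ generate a lattice $\mathcal{L}\subseteq\R^3$ of covolume at least $cDL^2$.

Let $\phi_1,\phi_2,\phi_3:[0,1]\to\R^3$ be the piecewise linear curves traced by $\pi\xi$, $-\pi g\gamma$, $-\pi h\gamma$, so that $\phi_i(1)-\phi_i(0)=v_i$. The map $F(t_1,t_2,t_3):=\sum_i\phi_i(t_i)$ induces a continuous map from $\R^3/\Z^3$ to $\R^3/\mathcal{L}$. Linear interpolation gives a homotopy from this map to the homeomorphism induced by $t\mapsto\sum_it_iv_i$. It therefore has non-zero degree, and is onto. Consequently $F([0,1]^3)$ has volume at least $cDL^2$. This set is covered by the cubes of side $3$ centred at the points of $\pi(\xi-g\gamma-h\gamma)$, and the lemma follows.
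\end{proof}

Fix $K\in\mathcal{K}_D$ and a path $\gamma=(\gamma_0,\dots,\gamma_\ell)$. For $g\in\Gamma$ and $0\leq n\leq\ell$, define
\[V^g_n:=\left\{x\in K:\ \big(x+g(\gamma_m-\gamma_n)\big)_{n\leq m\leq\ell}\mbox{ is an escape path}\right\},\hspace{20pt}w_n:=\sum_{g\in\Gamma}|V_n^g|.\]

\begin{propn}\label{exits}
If $\gamma$ has span at least $L\geq D$, then
\[\sum_{n=0}^\ell\left(\frac DL+\sqrt{\frac{w_n}{D}}\right)\geq cL.\]
\end{propn}
\begin{proof}
Let $\xi$ be a path in $K$ of span at least $D$, choose $g,h,\pi$ as in Lemma \ref{sumset}, and set
\[Z:=\xi-g\gamma-h\gamma,\hspace{20pt}Z':=(\Lambda_{3D}-g\gamma_\ell-h\gamma)\cup(\Lambda_{3D}-g\gamma-h\gamma_\ell).\]
A three-dimensional cube of side $6D+1$ covers at most $(6D+1)^2$ new points when it is moved by one step. Since $\ell\geq D$, this gives $|\pi Z'|\leq CD^2\ell$, and hence
\[|Z\setminus Z'|\geq cDL^2-CD^2\ell.\]

Let $z\in Z\setminus Z'$. Because $z\in Z$, there is a pair $(m,n)$ for which $x:=z+g\gamma_m+h\gamma_n$ belongs to $K$. Choose such a pair with $m+n$ maximal. For $m'>m$, the point
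\[x+g(\gamma_{m'}-\gamma_m)=z+g\gamma_{m'}+h\gamma_n\]
is not in $K$, by maximality. Moreover $x+g(\gamma_\ell-\gamma_m)\notin\Lambda_{3D}$, because $z\notin Z'$. Thus $x\in V^g_m$, and in the same way $x\in V_n^h$. The triple $(m,n,x)$ determines $z$, and so
\[|Z\setminus Z'|\leq\sum_{m,n}|V^g_m\cap V^h_n|\leq\sum_{m,n}\sqrt{w_mw_n}.\]
We have shown that $cL^2\leq CD\ell+(\sum_n\sqrt{w_n/D})^2$. One of the two terms on the right is at least half of the left-hand side, and in either case the result follows.
\end{proof}

\section{Modulus results}\label{modulus}

We return to general $d\geq2$. The main step towards Theorem \ref{modthm} is the following first moment bound at a single scale.

\begin{propn}\label{firstmoment}
There exists $\alpha\in(0,1)$ with the following property. For all large $r$ there is a positive integer $L'\leq r$ such that, for all $p\leq p_c+r^{-1}$, all finite $G$ and all $o\in G$,
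\[\EE M_{L'}(\mathcal{C}^p_G(o))\leq r^{-\alpha}\,\EE|\mathcal{C}^p_G(o)|.\]
If $d\geq3$, one can take $\alpha=ab/13$.
\end{propn}
\begin{proof}
We may assume that $p>0$. Write $Q:=\mathcal{C}^p_G(o)$. We will use the following observation.
\begin{quote}
$(*)$ Every path in $Q$ of span at least $2L$ has a subpath $(\gamma_0,\dots,\gamma_\ell)$, in one of its two orientations, which has span at least $L$ and is such that each $\gamma_n$ is joined to $o$ by a path in $Q$ that uses no edge of $(\gamma_n,\dots,\gamma_\ell)$.
\end{quote}
Indeed, follow a path in $Q$ from $o$ until it first meets the given path. The meeting point divides the given path into two parts, and we take the part with the larger span, oriented away from that point.

Suppose first that $d=2$, where we can use the thin backbone argument of \cite{KestenRW}, \cite{GL}. Let $L:=\lfloor r^{1/3}\rfloor$, and let $\rho(y)$ be the indicator of the event that $y$ is joined to $o$ and to $\partial\Lambda_L(y)$ by edge-disjoint open paths in $G$. By $(*)$ with $2L$ in place of $L$, every path in $Q$ of span at least $4L$ has $\rho$-weight at least $L$. The BK inequality thus gives $\EE M_{4L}(Q)\leq16\PP_p(0\lr\partial\Lambda_L)\EE|Q|$. The probability here is at most $\PP_{p_c}(0\lr\partial\Lambda_L)+CL^2/r$, and $\PP_{p_c}(0\lr\partial\Lambda_L)\leq CL^{-c}$ in the plane (\cite{Grimmett}, Theorem 11.89). This proves the result for $d=2$.

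Now let $d\geq3$. By Proposition \ref{barrier}, there exist $D\in[r^{a/6},r^{1/2}]$ and $K\in\mathcal{K}_D$ with $\esc_D(K)\leq D^{1-b/2}$. Set
\[L:=\lceil D^{1+b}\rceil,\hspace{15pt}u:=\lfloor D^{1/(4d)}\rfloor,\hspace{15pt}q:=\min\{p,q(D)\},\hspace{15pt}\delta:=\frac{p-q}{p}\leq CD^{b-1}.\]
We will prove the result with $L'=3L$.

We begin by dealing with $q$-open paths. For $y\in G$, let $\Theta(y)$ be the number of pairs $(g,x)\in\Gamma\times K$ for which $G$ contains two edge-disjoint paths of the following kinds: a $p$-open path from $o$ to $y$, and a $q$-open path $\xi$ from $y$ such that $x+g(\xi-y)$ is an escape path from $x$. By the BK inequality and symmetry, $\EE\Theta(y)\leq|\Gamma|\,\esc_D(K)\PP(y\in Q)$. Therefore the weight
\[\rho_0(y):=\left(\frac DL+\sqrt{\frac{\Theta(y)}{D}}\right)\one_{\{y\in Q\}}\]
satisfies
\begin{equation}\label{rho0}
\EE\sum_y\rho_0(y)^2\leq CD^{-b/2}\EE|Q|.
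\end{equation}
If we apply $(*)$ to a $q$-open path, then the resulting subpath has $\Theta(\gamma_n)\geq w_n$ for all $n$. Hence, by Proposition \ref{exits},
\begin{equation}\label{qpaths}
\mbox{every $q$-open path in $Q$ of span at least $2L$ has $\rho_0$-weight at least $cL$.}
\end{equation}

We next extend this to all paths in $Q$. For each edge $e$, fix one of its ends $e_-$ and put $B_e:=\Lambda_u(e_-)$. Say that $e$ is \emph{$t$-bypassed} if its ends are joined by a $t$-open path in $G\cap B_e$ that does not use $e$. Say that an edge of $Q$ is \emph{weak} if it is not $q$-open, and \emph{inner} if it is the central edge of a path in $Q$ with $2u$ vertices. For edges $e$ of $Q$, define
\[\Phi_1(e):=\one_{\{e\text{ weak}\}}\sum_{y\in B_e}\rho_0(y),\hspace{20pt}\Phi_2(e):=L\one_{\{e\text{ weak, inner and not $q$-bypassed}\}},\]
and let both be zero for other edges. We claim that every path $\gamma$ in $Q$ of span at least $3L$ satisfies
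\begin{equation}\label{ppaths}
\sum_{y\in\gamma}\rho_0(y)+\sum_{e\in\gamma}\left(\Phi_1(e)+\Phi_2(e)\right)\geq cL.
\end{equation}
To see this, delete the first and last $u$ edges of $\gamma$. What remains has span at least $2L$, and all of its edges are inner. If one of them is weak and not $q$-bypassed, then (\ref{ppaths}) is clear. Otherwise, replace each weak edge by a $q$-open bypass, erase loops, and apply (\ref{qpaths}).

Let $\mathcal{F}$ be the $\sigma$-algebra generated by the $p$-open configuration, which determines $Q$. Taking conditional expectations in (\ref{ppaths}), we see that a constant multiple of
\[\rho(y):=\EE\Big(\rho_0(y)+\sum_{e\ni y}(\Phi_1(e)+\Phi_2(e))\ \Big|\ \mathcal{F}\Big)\]
is admissible in the definition of $M_{3L}(Q)$. Thus
\begin{equation}\label{threeterms}
\EE M_{3L}(Q)\leq C\,\EE\Big(\sum_y\rho_0(y)^2+\sum_e\EE(\Phi_1(e)|\mathcal{F})^2+\sum_e\EE(\Phi_2(e)|\mathcal{F})^2\Big).
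\end{equation}
Given $\mathcal{F}$, the edges of $Q$ are weak independently with probability $\delta$. By the Cauchy--Schwarz inequality,
\[\EE(\Phi_1(e)|\mathcal{F})^2\leq\delta|B_e|\sum_{y\in B_e}\EE(\rho_0(y)^2|\mathcal{F}).\]
Since $\delta u^{2d}\leq C$, the second sum in (\ref{threeterms}) contributes at most a constant multiple of the first. For the third sum, note that $\EE(\Phi_2(e)|\mathcal{F})\leq L\delta$ always. If $e$ is $p$-bypassed, then this improves to $L\delta^2|B_e|$, because $e$ and some edge of a given bypass must both be weak. Writing $N$ for the number of inner edges of $Q$ that are not $p$-bypassed, we obtain
\begin{equation}\label{third}
\sum_e\EE(\Phi_2(e)|\mathcal{F})^2\leq CL^2\delta^2\left(N+\delta^2u^{2d}|Q|\right)\leq CD^{4b}\left(N+D^{-1}|Q|\right).
\end{equation}

It remains to estimate $\EE N$. Let $m:=\lfloor u/4\rfloor$, and consider the $u^d$ translates of the standard partition of $\Z^d$ into cubes of $u^d$ vertices. Suppose that $e$ is counted by $N$. For a proportion at least $2^{-d}$ of these partitions, the cube of $e_-$ contains $\Lambda_m(e_-)$. That cube lies in $B_e$, and so $e$ is then a bridge of its piece, with at least $m$ vertices on each side. We apply the first part of Lemma \ref{explore} with $f=\br_m$, as Lemma \ref{bridges} permits, and average over the partitions. This gives
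\[\EE N\leq Cm^{-1/4}\EE|Q|\leq CD^{-1/(16d)}\EE|Q|.\]
Finally, $4b-1/(16d)\leq-b/2$, and so (\ref{rho0}), (\ref{threeterms}) and (\ref{third}) imply that
\[\EE M_{3L}(Q)\leq CD^{-b/2}\EE|Q|\leq Cr^{-ab/12}\EE|Q|.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{modthm}]
Apply Proposition \ref{firstmoment} with $r=s^{1/(4d)}$, and let $L'\leq r$ be the resulting scale. We use the second part of Lemma \ref{explore}, with $f=M_{L'}$, $\eta=r^{-\alpha}$ and $t=2\sqrt s$, for each of the $2^d$ partitions that define the $L'$-pieces. By Lemma \ref{patch}, outside an event of probability $2^de^{-2\sqrt s}\leq e^{-\sqrt s}$ we have
\[M_s(Q)\leq C\left(s^{-\alpha/(4d)}|Q|+s^{3/4}\right).\]
If $|Q|\leq s$, then $Q$ contains no path of span $s$, and $M_s(Q)=0$. Otherwise $s^{3/4}\leq s^{-1/4}|Q|$. The theorem follows with $\zeta:=\alpha/(5d)$.
\end{proof}

\section{Quenched heat kernel bounds}\label{quenched}

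To pass from the modulus to the walk, we use the exponential weight method of Agmon \cite{Agmon} and Davies \cite{Davies}. This requires no stationarity of the environment.

\begin{lem}\label{agmon}
There exists $C_2<\infty$ such that the following holds. Let $r>s\geq1$ be integers and $\eta\in(0,1]$. Let $H$ be the open cluster of $0$ in $\Lambda_r$, and suppose that $M_s(Q)\leq\eta|Q|$ for every $s$-piece $Q$ of $H$. If $\lambda>0$ and $C_2\lambda^2s^{2d}\leq1$, then
\[P^\omega_0(T_r\leq t)\leq2|\Lambda_r|^{1/2}\exp\left(C_2\lambda^2\eta t-\frac{\lambda r}{4}\right),\hspace{20pt}\forall t\geq0.\]
\end{lem}
\begin{proof}
We may assume that $\partial:=H\cap\partial\Lambda_r$ is non-empty. Until it hits $\partial$, the process $Y$ agrees with the corresponding walk on the graph $H$, whose Dirichlet form is $\mathcal{E}(f,f):=\sum_{\{y,y'\}\in H}(f(y)-f(y'))^2$. Let $\rho_Q$ and $\rho$ be the weights given by Lemma \ref{patch} for the $s$-pieces of $H$, and note that $\rho^2\leq(4s)^d$. Comparing $f(y)$ with the value of $f$ at a point of $Q$ where $f^2$ is smallest, we have
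\[f(y)^2\leq\frac2{|Q|}\sum_Qf^2+2|Q|\,\mathcal{E}_Q(f,f),\hspace{20pt}\forall y\in Q,\]
where $\mathcal{E}_Q$ includes only the edges of $Q$. Multiplying by $\rho_Q(y)^2$ and summing over $y$ and $Q$ gives
\begin{equation}\label{hardy}
\sum_H\rho^2f^2\leq C\Big(\eta\sum_Hf^2+s^{2d}\mathcal{E}(f,f)\Big).
\end{equation}

Give each edge $\{y,y'\}$ of $H$ the length $\rho(y)+\rho(y')$, and let $\psi$ be the resulting distance to $\partial$. By Lemma \ref{patch}, $\psi(0)\geq r/4$. Put $\mu:=C_2\lambda^2\eta$, and consider the inner product $\langle f,g\rangle:=\mathcal{E}(f,g)+\mu\sum_Hfg$, with norm $\|\cdot\|$. Let $v(y)$ be the expectation of $e^{-\mu T}$, where $T$ is the hitting time of $\partial$ by the walk started at $y$. Then $v=1$ on $\partial$, and $v$ is orthogonal to all functions that vanish on $\partial$. In particular, $\|v\|^2\leq\|1\|^2=\mu|H|$.

Put $\chi:=e^{\lambda\psi}-1$ and $f:=e^{\lambda\psi}v$. Since $\chi$ vanishes on $\partial$,
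\begin{align*}
\|f-v\|^2=\|\chi v\|^2-\langle v,\chi^2v\rangle&=\sum_{\{y,y'\}\in H}(\chi(y)-\chi(y'))^2v(y)v(y')\\
&=\sum_{\{y,y'\}\in H}4\sinh^2\Big(\frac{\lambda(\psi(y)-\psi(y'))}{2}\Big)f(y)f(y').
\end{align*}
If $C_2$ is large, then $\lambda|\psi(y)-\psi(y')|\leq\lambda(\rho(y)+\rho(y'))\leq1$ on every edge. Each term of the last sum is then at most $4\lambda^2(\rho(y)^2+\rho(y')^2)f(y)f(y')$. Using $f(y)f(y')\leq2f(y)^2+(f(y)-f(y'))^2$ and (\ref{hardy}), we obtain
\[\|f-v\|^2\leq C\lambda^2\Big(\eta\sum_Hf^2+s^{2d}\mathcal{E}(f,f)\Big),\]
where $C$ does not depend on $C_2$. For $C_2\geq4C$, the right-hand side is at most $\|f\|^2/4$, and so $\|f\|\leq2\|v\|$. It follows that $\mu f(0)^2\leq4\mu|H|$, and therefore $v(0)\leq2|H|^{1/2}e^{-\lambda r/4}$. To finish, note that $P^\omega_0(T_r\leq t)\leq e^{\mu t}v(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exitthm}]
Set $\varepsilon:=\zeta/(25d)$, and
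\[s:=\lfloor r^{1/(4d)}\rfloor,\hspace{20pt}\eta:=r^{-5\varepsilon},\hspace{20pt}\lambda:=r^{2\varepsilon-1}.\]
For large $r$ we have $s^{-\zeta}\leq\eta$ and $C_2\lambda^2s^{2d}\leq1$. Every $s$-piece of $H$ is the open cluster of some vertex in the intersection of $\Lambda_r$ with one of the $2^d$ cubes containing that vertex. By Theorem \ref{modthm}, the hypothesis of Lemma \ref{agmon} therefore fails with probability at most $2^d|\Lambda_r|e^{-\sqrt s}\leq e^{-r^\varepsilon}$. When it holds,
\[P^\omega_0\left(T_r\leq2r^{2+\varepsilon}\right)\leq2|\Lambda_r|^{1/2}\exp\left(2C_2-r^{2\varepsilon}/4\right)\leq\tfrac12e^{-r^\varepsilon},\]
which proves the result for $T_r$. Now realise $X$ as the jump chain of $Y$. The holding times of $Y$ have mean at most one, except at an isolated vertex, where there is nothing to prove. By Markov's inequality, conditionally on $X$, we have $T_r\leq2\tau_r$ with probability at least $1/2$. Hence $P^\omega_0(\tau_r\leq r^{2+\varepsilon})\leq2P_0^\omega(T_r\leq2r^{2+\varepsilon})$, and the proof is complete.
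\end{proof}

\begin{proof}[Proof of Theorem \ref{quenchedthm}]
The exceptional event of Theorem \ref{exitthm} depends only on the edges of $\Lambda_r$. By Lemma \ref{abscont}, for large $r$,
\begin{equation}\label{iicexit}
\EE_{\iic}P^\omega_0(\tau_r\leq r^\beta)\leq(1+r^{10d^2})e^{-r^\varepsilon}.
\end{equation}
By the Borel--Cantelli lemma, almost surely $\tau_r>r^\beta$ for all large $r$, and (a) follows.

For (b), let $F_n$ be the event that
\[P^\omega_z(\tau_r\leq r^\beta)\leq\tfrac12\hspace{15pt}\mbox{for all $z\in\Lambda_{2n}$ and all integers $r\in[(\ln n)^{2/\varepsilon},n]$.}\]
This event depends only on the edges of $\Lambda_{3n}$, and $\PP_{p_c}(F_n^c)\leq Cn^{d+1}e^{-(\ln n)^2}$ for large $n$. Lemma \ref{abscont} and the Borel--Cantelli lemma show that, $\PP_{\iic}$-a.s., $F_n$ holds for all large $n$. Fix such an $n$, and $x\in\Lambda_n$.

For the upper bound we may assume that $R:=|x-y|\in[1,n]$. Let
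\[r:=\left\lceil\max\left\{(8n/R)^{1/(\beta-1)},\,(\ln n)^{2/\varepsilon}\right\}\right\rceil.\]
It is enough to show that $P^\omega_x(\tau_R\leq n)\leq2e^{-R/(16r)}$, and this is trivial if $r>R$. Otherwise, let $k:=\lfloor R/r\rfloor\geq R/(2r)$. Put $\nu_0:=0$, and let $\nu_i$ be the first time after $\nu_{i-1}$ at which $X$ is at distance $r$ from $X_{\nu_{i-1}}$. Then $\tau_R\geq\nu_k$. Say that $i$ is slow if $\nu_{i-1}>n$ or $\nu_i-\nu_{i-1}>r^\beta$. The walk stays in $\Lambda_{2n}$ up to time $n$, and so, on $F_n$, each $i$ is slow with conditional probability at least $1/2$ given the past. If $\nu_k\leq n$, then at most $n/r^\beta\leq R/(8r)\leq k/4$ of the indices $1,\dots,k$ are slow. By Hoeffding's inequality, this has probability at most $e^{-k/8}\leq e^{-R/(16r)}$.

For the lower bound, take $r:=\lceil n^{1/\beta}\rceil$, so that $P^\omega_x(X_n\in\Lambda_r(x))\geq1/2$ on $F_n$. Reversibility and the Cauchy--Schwarz inequality give
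\[P^\omega_x(X_{2n}=x)\geq\frac1{2d}\sum_yP^\omega_x(X_n=y)^2\geq\frac{1}{8d|\Lambda_r|}\geq cn^{-d/\beta}.\qedhere\]
\end{proof}

\section{Annealed bounds}\label{annealed}

The bound on the IIC follows by summing the exit time estimate. For the diffusivity, we use the fact that Theorem \ref{exitthm} remains valid above $p_c$ up to distance $(p-p_c)^{-1}$, and that the mean square displacement grows at most linearly thereafter.

\begin{proof}[Proof of Theorem \ref{annealedthm}]
By (\ref{iicexit}),
\[\EE_{\iic}E^\omega_0\Big(\max_{k\leq n}|X_k|^2\Big)\leq\sum_{r\leq n^{1/\beta}}2r+\sum_{r>n^{1/\beta}}2r\,\EE_{\iic}P^\omega_0(\tau_r\leq r^\beta)\leq Cn^{2/\beta}.\]

Now let $p>p_c$, write $\|\cdot\|_2$ for the Euclidean norm, and set
\[m(t):=\EE_p\left(E^\omega_0\|Y_t\|_2^2\ \big|\ 0\lr\infty\right).\]
The kernel $h_t(x,y):=P^\omega_x(Y_t=y)$ is symmetric, and vanishes unless $x\lr y$. Decomposing according to the position at time $t$, and translating this position to the origin, we find that
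\[m(2t)=\EE_p\Big(\sum_{x,y}h_t(0,x)h_t(0,y)\|y-x\|_2^2\ \Big|\ 0\lr\infty\Big)\leq2m(t),\]
since the inner sum is twice the variance of $Y_t$ under $P_0^\omega$. The invariance principle and Fatou's lemma now give, for every $t>0$,
\begin{equation}\label{subadd}
d\,\sigma^2(p)\leq\liminf_{k\to\infty}\frac{m(2^kt)}{2^kt}\leq\frac{m(t)}{t}.
\end{equation}
The number of jumps made by $Y$ up to time $t$ is dominated by a Poisson variable of mean $2dt$, and so $E^\omega_0\|Y_t\|_2^4\leq Ct^4$ for $t\geq1$. Taking $t=1$ in (\ref{subadd}) shows that $\sigma^2(p)\leq C$. We may therefore assume that $r:=\lfloor(p-p_c)^{-1}\rfloor$ is large. By Theorem \ref{exitthm}, the Cauchy--Schwarz inequality and the bound $\theta(p)\geq c/r$ that follows from (\ref{standard}),
\[m(r^\beta)\leq dr^2+Cr^{2\beta}\left(\frac{2e^{-r^\varepsilon}}{\theta(p)}\right)^{1/2}\leq Cr^2.\]
Substituting $t=r^\beta$ into (\ref{subadd}), we conclude that $\sigma^2(p)\leq Cr^{-\varepsilon}\leq C(p-p_c)^\varepsilon$.
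\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{Agmon} S. Agmon, \emph{Lectures on exponential decay of solutions of second-order elliptic equations}, Princeton University Press, 1982.

\bibitem{Barlow} M. T. Barlow, Random walks on supercritical percolation clusters, \emph{Ann. Probab.} \textbf{32} (2004), 3024--3084.

\bibitem{BT} I. Benjamini and V. Tassion, Homogenization via sprinkling, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} \textbf{53} (2017), 997--1005.

\bibitem{BB} N. Berger and M. Biskup, Quenched invariance principle for simple random walk on percolation clusters, \emph{Probab. Theory Related Fields} \textbf{137} (2007), 83--120.

\bibitem{BR} A. Blanc-Renaudie, Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$, arXiv:2610.10502.

\bibitem{BRH} A. Blanc-Renaudie and T. Hutchcroft, Super-Brownian limits and the $k$-point function for high-dimensional percolation, arXiv:2607.22387.

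\bibitem{CCF} M. Cabezas, D. A. Croydon and A. Fribergh, Scaling limits of random walks on critical percolation clusters, arXiv:2612.14042.

\bibitem{Cerf} R. Cerf, A lower bound on the two-arms exponent for critical percolation on the lattice, \emph{Ann. Probab.} \textbf{43} (2015), 2458--2480.

\bibitem{CC} J. T. Chayes and L. Chayes, Bulk transport properties and exponent inequalities for random resistor and flow networks, \emph{Comm. Math. Phys.} \textbf{105} (1986), 133--152.

\bibitem{Croydon} D. A. Croydon, Volume growth and heat kernel estimates for the continuum random tree, \emph{Probab. Theory Related Fields} \textbf{140} (2008), 207--238.

\bibitem{DHS} M. Damron, J. Hanson and P. Sosoe, Subdiffusivity of random walk on the 2D invasion percolation cluster, \emph{Stochastic Process. Appl.} \textbf{123} (2013), 3588--3621.

\bibitem{DMMY} I. \DJ ankovi\'c, M. Markering, J. Miller and Y. Yuan, The scaling limit of random walk and the intrinsic metric on planar critical percolation, arXiv:2604.14122.

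\bibitem{Davies} E. B. Davies, Explicit constants for Gaussian upper bounds on heat kernels, \emph{Amer. J. Math.} \textbf{109} (1987), 319--333.

\bibitem{DCT} H. Duminil-Copin and V. Tassion, A new proof of the sharpness of the phase transition for Bernoulli percolation on $\Z^d$, \emph{Enseign. Math.} \textbf{62} (2016), 199--206.

\bibitem{FvdH} R. Fitzner and R. van der Hofstad, Mean-field behavior for nearest-neighbor percolation in $d>10$, \emph{Electron. J. Probab.} \textbf{22} (2017), paper no.\ 43.

\bibitem{GL} S. Ganguly and J. R. Lee, Chemical subdiffusivity of critical 2D percolation, \emph{Comm. Math. Phys.} \textbf{389} (2022), 695--714.

\bibitem{deGennes} P.-G. de Gennes, La percolation: un concept unificateur, \emph{La Recherche} \textbf{7} (1976), 919--927.

\bibitem{Gouere} J.-B. Gou\'er\'e, On the proof of the Kozma--Nitzan conjecture, arXiv:2610.30063.

\bibitem{Grimmett} G. Grimmett, \emph{Percolation}, second edition, Springer, 1999.

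\bibitem{GHL} C. Gu, T. Hutchcroft and X. Li, Diffusivity and metric exponents for slightly supercritical percolation in high dimensions, arXiv:2611.30115.

\bibitem{HH} J. Hermon and T. Hutchcroft, Supercritical percolation on nonamenable graphs: isoperimetry, analyticity, and exponential decay of the cluster size distribution, \emph{Invent. Math.} \textbf{224} (2021), 445--486.

\bibitem{HHH} M. Heydenreich, R. van der Hofstad and T. Hulshof, Random walk on the high-dimensional IIC, \emph{Comm. Math. Phys.} \textbf{329} (2014), 57--115.

\bibitem{vdHJ} R. van der Hofstad and A. A. J\'arai, The incipient infinite cluster for high-dimensional unoriented percolation, \emph{J. Stat. Phys.} \textbf{114} (2004), 625--663.

\bibitem{KestenIIC} H. Kesten, The incipient infinite cluster in two-dimensional percolation, \emph{Probab. Theory Related Fields} \textbf{73} (1986), 369--394.

\bibitem{KestenRW} H. Kesten, Subdiffusive behavior of random walk on a random cluster, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{22} (1986), 425--487.

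\bibitem{KozmaNachmias} G. Kozma and A. Nachmias, The Alexander--Orbach conjecture holds in high dimensions, \emph{Invent. Math.} \textbf{178} (2009), 635--654.

\bibitem{KozmaNitzan} G. Kozma and S. Nitzan, A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality, arXiv:2401.12397.

\bibitem{LSS} T. M. Liggett, R. H. Schonmann and A. M. Stacey, Domination by product measures, \emph{Ann. Probab.} \textbf{25} (1997), 71--95.

\bibitem{MP} P. Mathieu and A. Piatnitski, Quenched invariance principles for random walks on percolation clusters, \emph{Proc. R. Soc. Lond. Ser. A} \textbf{463} (2007), 2287--2307.

\bibitem{OS} R. O'Donnell and R. A. Servedio, Learning monotone decision trees in polynomial time, \emph{SIAM J. Comput.} \textbf{37} (2007), 827--844.

\bibitem{OpenAI} OpenAI, No percolation at criticality on quasi-transitive graphs, preprint (2026), github.com/openai/math.

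\bibitem{Petridis} G. Petridis, New proofs of Pl\"unnecke-type estimates for product sets in groups, \emph{Combinatorica} \textbf{32} (2012), 721--733.

\bibitem{Ising} \emph{Polynomial one-arm decay for the critical Ising model in dimension three}, arXiv:2612.12311.

\bibitem{SS} V. Sidoravicius and A.-S. Sznitman, Quenched invariance principles for walks on clusters of percolation or among random conductances, \emph{Probab. Theory Related Fields} \textbf{129} (2004), 219--244.

\end{thebibliography}

\end{document}
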